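\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Nearly Optimal Cooperative Collect\\ Against a Strong Adversary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Solve}{\mathop{\rm Solve}\nolimits}
\newcommand{\work}{\mathop{\rm work}\nolimits}

\begin{document}

\maketitle

\begin{abstract}
In the \emph{cooperative collect} problem, each of $n$ asynchronous
processes must learn the values in $n$ single-writer registers. We give
a wait-free randomized algorithm that uses an expected total of
$O(n\log n\,(\log\log n)^3)$ reads and writes against a strong
adversary, one that sees the entire state of the system. This matches
the $\Omega(n\log n)$ lower bound up to the factor $(\log\log n)^3$. The
best published bounds were $O(n\log^7 n)$ against this adversary and
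$O(n\log^3 n)$ against a weaker one. If at most $n^{1-\epsilon}$
processes take part, the same algorithm does $O(n\log n)$ work, which is
optimal.

As a consequence, the best possible competitive latency of a randomized
collect is $\log^{1+o(1)}n$. The main new tool is a way of making a
random read that other processes can finish if the adversary stops the
reader after seeing its choice.
\end{abstract}

\section{Introduction}

Many wait-free algorithms spend most of their steps on \emph{collects},
in which a process obtains the value of every other process's register.
If all $n$ processes do this separately, the total work is
$\Theta(n^2)$. They can do better by writing down what they have
learned, so that one read delivers many values. In a synchronous system
everyone's knowledge can double in each round, and $O(n\log n)$ steps
suffice.

We would like to know how much more it costs to cooperate when an
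adversary controls the timing. We show that it costs at most a factor
polynomial in $\log\log n$, even if the adversary sees every register
and every coin that has been flipped.

Section~\ref{sec-history} reviews earlier work on the problem, and
Section~\ref{sec-approach} describes our results and the plan of the
paper.

\subsection{Cooperative collect and competitive analysis}
\label{sec-history}

The problem was isolated by Saks, Shavit, and Woll~\cite{SSW}. Ajtai,
Aspnes, Dwork, and Waarts~\cite{AADW} gave a deterministic asynchronous
algorithm with $O(n^{3/2}\log^2 n)$ work. They also introduced
\emph{competitive latency}, which compares an algorithm with the best
distributed algorithm for the same schedule. Aspnes and
Waarts~\cite{AW} developed a compositional theory of competitiveness
with collect as its basic subroutine. They expected better collect
algorithms to exist even against an adversary with complete knowledge of
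the system.

Two improvements followed. Aspnes and Hurwood~\cite{AH} obtained
$O(n\log^3 n)$ work and competitive latency $O(\log^3 n)$ by having
processes read random registers, under a weaker, content-oblivious
adversary. Chlebus, Kowalski, and Shvartsman~\cite{CKS} used expanders to
obtain a deterministic algorithm with $O(n\log^7 n)$ work and competitive
latency $O(\log^7 n)$. To our knowledge these remain the best published
bounds. The known lower bound on work is $\Omega(n\log n)$;
see~\cite{AH}.

\subsection{Our approach}
\label{sec-approach}

Our main result, Theorem~\ref{thm-collect}, is an algorithm that never
errs and does $O(n\log n\,(\log\log n)^3)$ expected work against a strong
adversary.

The difficulty with random reads is that the adversary can wait for a
process to choose a useful register and stop it before it writes. We
therefore make each choice in two parts. The process first announces a
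long random list of registers, and only then picks the one entry that it
will read. If it is stopped, a helper can read the whole list. The
adversary may instead stop it before it announces a promising list. But
promising lists are far more common than useful reads, and in a small
team of processes the adversary soon runs out of processes to stop.

Helping is affordable only when each process has many steps to spare,
which means that few processes are running. So the algorithm proceeds in
stages. Each stage allows more steps per process than the one before,
and is reached by fewer processes.

After giving the model in Section~\ref{sec-model}, we define in
Section~\ref{sec-mixers} a subroutine called a \emph{mixer}, which
reduces the number of values that a process is missing. We construct one
mixer for many processes and one for few. Repeating a mixer until nothing
is missing could cost an extra factor of $\log n$.
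Section~\ref{sec-composition} avoids this by composing mixers
recursively. Section~\ref{sec-collects} assembles the stages and gives
the lower bound, and Section~\ref{sec-applications} applies the result
to competitive latency and to task allocation.
Section~\ref{sec-conclusions} discusses related techniques and what is
left open.

\section{Model}
\label{sec-model}

There are $n$ processes, each of which owns an atomic single-writer
multi-reader register. A register has an \emph{input field}, with an
arbitrary initial value, and a scratch field. A \emph{step} reads or
writes one register. Local computation, including coin flips, is free
and takes place as soon as the preceding step is over. The
\emph{strong adversary} chooses which process takes each step, knowing
the whole execution so far. It may stop any process forever.

In a \emph{one-shot collect}, each process that runs to completion must
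output all $n$ inputs. The \emph{work} is the total number of steps.
Repeated collects are treated in Section~\ref{sec-latency}.

We call reading the $j$-th input \emph{job} $j$. Whenever a process
writes, it stores its entire history in its scratch field, including the
histories that it has read. A process \emph{knows} the events recorded in
its history, and it \emph{misses} a job if it knows no execution of that
job. As in earlier work, the registers are large. Polynomial size
suffices for our one-shot algorithm, since its executions have
polynomially many events. Different instances of a subroutine are
distinguished by names recorded in the histories.

Processes are numbered from $0$ to $n-1$. A \emph{block} is an interval
of processes of the form $[i2^h,(i+1)2^h)$. Logarithms are to base $2$,
and $\lambda=\log\log n$. We assume that $n$ is a sufficiently large
power of $2^9$. This costs only a constant factor, since we can add dummy
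processes that never run and simulate reads of their registers. An event
is \emph{negligible} if it has probability $O(n^{-10})$.

\section{Mixers}
\label{sec-mixers}

A mixer is run by a block of processes on a set $S$ of jobs. Each process
of the block may enter at any time, or never. Its \emph{pool} is the set
of jobs in $S$ that it misses on entry. While communicating with the
others it executes random jobs from its pool, and it leaves when it has
heard of enough such executions.

\begin{definition}
\label{def-mixer}
Let $\rho\ge2$ and $H\ge\max(\rho^2,\log^4 n)$ be powers of two, and
consider a block of size $b\ge H$. A \emph{batch} consists of
$\beta=12\rho\log b$ executions of jobs drawn independently and uniformly
from one's pool; it is vacuous if the pool is empty. A \emph{mixer} with
\emph{ratio} $\rho$ and \emph{cap} $H$ is a procedure in which processes
accumulate \emph{credit}, subject to the following rules.
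\begin{enumerate}
\item The credit of a process is at most the number of steps it has
taken in the procedure.
\item Before raising its credit to $x$, a process brings its number of
completed batches up to $\lceil x/\beta\rceil$.
\item A process that leaves knows of at least $W=8b\log\rho$ credit,
summed over all processes.
\end{enumerate}
No process is allowed more than $H$ steps.
\end{definition}

The cap is enforced by the caller. A process that is cut off is regarded
as stopped forever, and does not count as leaving. By the first and third
rules,
\begin{equation}
\label{eq-heard}
\mbox{a process that leaves knows the entries of at least $b/H$ processes.}
\end{equation}

\begin{lemma}
\label{lem-progress}
Fix $u$ with $0<u\le b$. Outside a negligible event, if every process
that enters a mixer misses at most $u$ jobs of $S$, then every process
that leaves misses fewer than $u/\rho$.
\end{lemma}

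\begin{proof}
Let $v=\lceil u/\rho\rceil$ and $s=\lceil W/\beta\rceil$. Suppose that a
process leaves while missing a set $U\subseteq S$ of size $v$. It knows
of $s$ completed batches. Each of them avoids $U$ and was drawn from a
pool containing $U$. Among the processes that performed them, let $q$ be
the first to enter.

Fix $q$ and condition on the execution up to its entry. There are at most
$(e\rho)^v$ choices of $U$ inside the pool of $q$. No process performs
more than $b^2$ batches, so there are at most $b^{3s}$ choices of the
batches. A later draw from a pool that contains $U$ and has size at most
$u$ avoids $U$ with conditional probability at most $e^{-v/u}$. Summing
over $q$ as well, the probability of failure is at most
\[
b\,(e\rho)^v\bigl(b^3e^{-\beta v/u}\bigr)^s .
\]
We have $3\ln b\le\beta v/(4u)$ and $\ln(e\rho)\le2\log\rho\le W/(4u)$.
So this is at most $be^{-Wv/(2u)}\le be^{-4b/\rho}$, which is negligible
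because $b/\rho\ge\sqrt b\ge\log^2 n$.
\end{proof}

The proof uses the cap only to limit each process to $b^2$ batches.

\subsection{A mixer for many processes}

The \emph{dense mixer} has ratio $\rho=2$ and requires $b\ge H^{5/2}$.
It has $L=\lceil c(\log b+\log^2H)\rceil$ levels, where $c$ is a large
constant. Each level has a fixed ordering of the block. For $d$ a power
of two, the \emph{groups of width $d$} at that level are obtained by
cutting the ordering into consecutive runs of $d$ processes.

At level $\ell$, a process first writes that it has reached the level.
Then, for $d=2,4,8,\ldots$, it reads its whole group of width $d$, until
it has found another process that has reached level $\ell$. It calls one
such process its \emph{partner}, performs any batches that are due, and
adds the final width $d$ to its credit. It leaves after level $L$.

\begin{lemma}
\label{lem-dense}
There are orderings for which this procedure is a mixer. Its work is
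$O(b(\log b+\log^2H)\log H)$ in every execution.
\end{lemma}

\begin{proof}
Of two processes that read the same group at the same level, the one that
wrote later sees the other. So at most $b/d$ processes are unsuccessful
at width $d$, and they spend at most $2b$ steps at width $2d$. The cap
allows $O(\log H)$ widths, so each level costs $O(b\log H)$. Batches add
a constant factor and $b\beta=O(b\log b)$ further steps. This gives the
work bound. It remains to establish the third rule of
Definition~\ref{def-mixer}.

\emph{Choosing the orderings.} Let $\gamma=2^{-21}$. For each power of
two $z\le\gamma b$, put
\[
d_z=\min\Bigl(H,\frac{2\gamma b}{z}\Bigr),\qquad
\theta_z=\frac{zd_z}{b}\le2^{-20},\qquad
\kappa_z=\Bigl\lceil\frac{64\log(b/z)}{\log(1/\theta_z)}\Bigr\rceil .
\]
Call a set $Y$ with $z\le|Y|<2z$ \emph{clustered} at a level if at least
$z/2$ of its members share their group of width $d_z$ with another member
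of $Y$. We claim that, for suitable orderings, every such $Y$ is
clustered at fewer than $\kappa_z$ levels.

Choose the orderings independently at random, and reveal the positions of
the members of $Y$ one at a time. Each falls in an already occupied group
with probability at most $2zd_z/(b-2z)\le4\theta_z$. Clustering requires
this to happen at least $z/4$ times, so it has probability at most
$2^{2z}(4\theta_z)^{z/4}\le\theta_z^{z/8}$.

Next, $\theta_z^{-z}\ge b^{0.3}$. For $z\le b^{0.3}$ this follows from
$H\le b^{0.4}$, and for larger $z$ from $\theta_z\le1/2$. Since $b$ is
large and $L=O(\log^2b)$, we get $L\le\theta_z^{-z/16}$. There are at
most $(eb/2z)^{2z}\le(b/z)^{3z}$ sets $Y$. The claim therefore fails for
a given $z$ with probability at most
\[
(b/z)^{3z}\bigl(L\,\theta_z^{z/8}\bigr)^{\kappa_z}
\le(b/z)^{3z}\,\theta_z^{z\kappa_z/16}\le(b/z)^{-z}\le1/b .
\]
Summing over the fewer than $\log b$ values of $z$ proves the claim.

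If $b/z\ge H^2$, then $1/\theta_z\ge\sqrt{b/z}$ and $\kappa_z\le128$.
The other $O(\log H)$ values of $z$ have $\kappa_z=O(\log H)$. Thus
$\sum_z\kappa_z=O(\log b+\log^2H)$, with a constant independent of $c$.

\emph{Counting credit.} Suppose that $p$ leaves. Let $Z_{L+1}=\{p\}$,
and obtain $Z_\ell$ from $Z_{\ell+1}$ by adding the level-$\ell$ partners
of its members. By downward induction, $p$ knows the history of every
member of $Z_{\ell+1}$ through the end of level $\ell$. Call level $\ell$
\emph{light} if the members of $Z_{\ell+1}$ together earn less than
$\gamma b$ credit at that level.

At all but at most $\log b$ levels, there is a power of two $z$ with
$z\le|Z_{\ell+1}|\le|Z_\ell|<2z$. Fix $z$, and let $Y$ be the largest of
the nested sets $Z_i$ that has size less than $2z$. If a level with this
value of $z$ is light, then $z\le\gamma b$, and fewer than $z/2$ members
of $Z_{\ell+1}$ have final width $2\gamma b/z$ or more. So at least $z/2$
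have final width at most $d_z$. Their partners lie in $Y$, and hence $Y$
is clustered at that level.

It follows that there are at most $\log b+\sum_z\kappa_z$ light levels.
For large enough $c$, at least $8/\gamma$ levels are not light, and $p$
knows of at least $8b=W$ credit.
\end{proof}

\subsection{A mixer for few processes}

The factor $\log H$ in Lemma~\ref{lem-dense} is too expensive when the
cap is large. The \emph{sparse mixer} avoids it, at the price of a charge
for each process that enters. It has a parameter $m\ge\log^{20}n$, a
power of two, from which we set
\[
\rho=m,\qquad \mu=m^3,\qquad g=8\mu,\qquad T=m^6,\qquad H=m^8,\qquad
G=m^9 .
\]
It requires $b\ge G$.

A process $p$ has eight \emph{ranges}. Seven are the blocks of sizes
$m^3,m^4,\ldots,m^9$ that contain $p$. The eighth, its \emph{global}
range, is the whole block of size $b$. A \emph{list} for a range is a
sequence of $g$ independent uniform members of that range. On entry, $p$
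draws a list for each range. It then repeats the following.

\begin{enumerate}
\item Perform a batch if one is needed for the next unit of credit. If
$p$ now knows of at least $W$ credit, leave.
\item Write, thereby \emph{announcing} the eight lists and earning one
unit of credit. Immediately afterwards, choose a uniformly random entry
of each list as the \emph{target} for that range, and draw eight new
lists. We call this whole event a \emph{probe}.
\item Read the registers of the eight targets.
\item After every $T$-th probe, perform a sweep.
\end{enumerate}

A process has \emph{joined} once it has made a probe. A \emph{sweep}
consists of up to $\mu$ visits. For each visit, $p$ considers the
processes that it knows to have joined and has not yet visited in this
sweep, and stops if there are none. Otherwise it picks one, $q$, for which
the smallest block containing both $p$ and $q$ is as small as possible.
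It reads the register of $q$, and then reads every register on the lists
in the latest announcement that it found there. Note that the first visit
is to $p$ itself.

This procedure is a mixer by construction. A sweep takes
$O(\mu g)=O(T)$ steps, so the work is $O(1)$ per probe, plus $O(\beta)$
for each process that enters.

\begin{theorem}
\label{thm-sparse}
Let $k$ be the number of processes that enter the sparse mixer. The
expected work is $O((b+m^7\,\E[k])\log b)$. Outside a negligible event,
the work is $O((b+m^7k)\log^3n)$.
\end{theorem}

\subsection{Proving the work bound}

We first show that the adversary cannot keep the targets away from a
fixed set. A sequence of probes is \emph{selected on-line} if the
decision to include each probe is made before the coins of that probe are
flipped. A probe in a finite sequence is \emph{loose} if the sequence
does not contain the next probe of the same process.

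\begin{lemma}
\label{lem-probe}
Condition on any prefix of an execution, and fix a set $A$ of processes
and a number $\alpha\le1/g$. Select up to $x$ later probes on-line, and
consider one of the eight kinds of range. Suppose that $A$ contains at
least an $\alpha$ fraction of this range for each selected probe. Then
the probability that $x$ probes are selected, at most $\alpha x\mu$ of
them are loose, and none has its target for this range in $A$ is at most
$2e^{-\alpha x/8}$.
\end{lemma}

\begin{proof}
Each selected probe draws a new list, which meets $A$ with conditional
probability at least $1-(1-\alpha)^g\ge g\alpha/2$. By the Chernoff
bound, the probability that $x$ lists are drawn and fewer than
$g\alpha x/4$ meet $A$ is at most $e^{-g\alpha x/16}\le e^{-\alpha x/8}$.

A list drawn at a probe that is not loose is announced at a selected
probe. So in the remaining case at least
$g\alpha x/4-\alpha x\mu=g\alpha x/8$ selected probes announce a list
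meeting $A$. The target is chosen after the announcement, so each of
these has its target in $A$ with conditional probability at least $1/g$.
The first $\lceil g\alpha x/8\rceil$ of them all miss with probability at
most $e^{-\alpha x/8}$.
\end{proof}

The following terms are used only in the analysis. At any time, the
\emph{teams} are the maximal blocks, among those of sizes
$m^3,\ldots,m^9$, in which at most $\mu$ processes have joined. They
partition the $b$ processes. We regard a team as splitting just before a
$(\mu+1)$-st member joins. For each of the six sizes larger than $\mu$,
at most $k/\mu$ blocks ever split, each into $m$ parts. So the number of
teams that ever exist is at most
\begin{equation}
\label{eq-teams}
b/G+6k/m^2 .
\end{equation}

We divide the probes of each team into consecutive \emph{rounds}. The
first $Q=8G\log m$ probes of a round are its \emph{sample}. The
\emph{token} of the round consists of the announcement of each probe in
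the sample, together with everything recorded in the register of that
probe's global target at the time of the probe. A later probe of the
round is \emph{informed} if the process making it knows the whole token,
and therefore writes it. The round is \emph{complete} at its $G$-th
informed probe, and the team's next probe begins a new round. If the team
splits, its current round ends without being complete.

\begin{lemma}
\label{lem-round}
There is a constant $c'$ such that, conditioned on the execution before a
round begins, and for every integer $t\ge1$, the round has more than
$c'tG\log m$ probes with probability at most $2^{-t}$. This holds even
without the cap.
\end{lemma}

\begin{proof}
Let $D$ be the team. Define a growing directed graph on $D$ by adding an
edge $p\to q$ whenever $p$ makes a probe whose target for the range $D$
is a process $q$ that has already joined. Say that $p$ \emph{reaches} $q$
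if there is a path, possibly empty, from $p$ to $q$. An edge appears as
soon as the target is chosen, whether or not the read is ever performed.

\emph{Sweeps follow paths.} Suppose that $p$ reaches $q$ when it starts a
sweep, and that it finishes the sweep while $D$ is still a team. We claim
that it visits $q$. Members of $D$ take priority in the sweep, and at
most $\mu$ have joined. So at some point $p$ has visited all the members
that it knows to have joined. Consider an edge $r\to r'$ that was present
at the start, where $r$ has been visited. If the probe that created the
edge was the latest one that $p$ found in the register of $r$, then $p$
itself read $r'$. Otherwise, a later announcement of $r$ contained the
result of its read of $r'$. Either way $p$ knows that $r'$ has joined, so
$r'$ has been visited too. The claim follows by induction along the path.

Let $P$ be the set of processes that made the probes in the sample. The
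same two cases, applied to global targets, show that a process that
visits all of $P$ after the sample has ended learns the token.

\emph{Any one process is soon reached.} Let $M=200G\log m$. Start at any
time at which $q$ has joined, and count the later probes of the round
that are made by processes not yet reaching $q$. We show that the count
exceeds $M$ with probability at most $1/(2\mu)$.

The set $A$ of processes reaching $q$ only grows, and it grows whenever a
process outside it chooses a target inside it. Let $X_a$ be the number of
counted probes made while $|A|=a$. Apply Lemma~\ref{lem-probe} at the
start of this period, with $\alpha=a/G\le1/g$. Among the first $x$ of
these probes, at most $\mu$ are loose. Hence, conditioned on the past,
\[
\Pr[X_a-1\ge x]\le2e^{-ax/(8G)}\qquad\mbox{for all $x\ge0$};
\]
when $ax<G$ the bound is trivial. Integrating this tail bound gives
\[
\E\bigl[e^{(X_a-1)/(16G)}\bigr]\le1+\frac{2}{2a-1}=\frac{2a+1}{2a-1}.
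\]
The product of these conditional bounds over $1\le a\le\mu$ is $2\mu+1$.
By Markov's inequality,
\[
\Pr\Bigl[\sum_aX_a>M\Bigr]\le(2\mu+1)e^{-(M-\mu)/(16G)}
\le(2\mu+1)m^{-12}\le\frac1{2\mu}.
\]

\emph{All of $P$ is soon reached.} Cut the probes after the sample into
\emph{attempts} of $7M+2G$ probes each. Call an attempt \emph{good} if,
for every member $q$, at most $M$ of its probes after $q$ has joined are
made by processes not reaching $q$. At most $\mu$ members join. Taking a
union bound over them in order of joining, each attempt is good with
conditional probability at least $1/2$. It suffices to show that the
round cannot continue past a good attempt.

Let $I_1$ be the first $3M$ probes of a good attempt and $I_2$ the next
$3M$. For each probe in $I_1$, at most $M$ probes in $I_2$ are made by
processes that do not reach its maker. By averaging, some probe in $I_2$
is made by a process $s$ that reaches the makers of at least $2M$ probes
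in $I_1$. For each $q\in P$, at most $M$ probes in $I_1$ are made by
processes not reaching $q$. So $s$ reaches a process that reaches $q$,
and thus $s$ reaches all of $P$.

At least $2G$ of the last $M+2G$ probes are made by processes that reach
$s$. Discard the first $T$ such probes of each process. This removes at
most $\mu T=G$ probes. Each remaining probe follows a full sweep that its
maker began while reaching all of $P$, so it is informed. The round is
therefore complete by the end of the attempt.
\end{proof}

We now show that tokens spread quickly from team to team.

\begin{lemma}
\label{lem-phases}
Outside a negligible event, the number of rounds is
\[
O\Bigl(\Bigl(\frac bG+\frac k{m^2}\Bigr)\frac{\log b}{\log m}\Bigr).
\]
\end{lemma}

\begin{proof}
Let $N=2b/G$. Divide the execution into consecutive \emph{phases}. A
round is \emph{full} if it begins and is completed in the same phase, and
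a phase ends as soon as it has $N$ full rounds. Say that a round $R'$
\emph{absorbs} $R$ if some probe in the sample of $R'$ has a global
target whose register already holds the token of $R$. In that case the
token of $R'$ contains the token of $R$.

We claim that, outside a negligible event, for every $i$ and $y\ge1$, any
$y$ full rounds of phase $i+1$ together absorb more than
$\min(N/2,y\sqrt m)$ full rounds of phase $i$.

Condition on the execution through the end of phase $i$. Fix a set $Y$ of
at most $\min(N/2,y\sqrt m)$ of its full rounds. Its other full rounds
contain at least $(N/2)G=b$ informed probes. By the cap, the set $A$ of
processes that made these probes has size at least $b/H$. Each of them
has written the token of a full round outside $Y$.

Now fix $y$ future rounds by their positions in the order in which rounds
begin, and select the probes of their samples. This selection is on-line.
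If all the samples are finished, there are $x=yQ$ probes, of which at
most $y\mu$ are loose. With $\alpha=1/H$ we have $\alpha x=8ym\log m$.
By Lemma~\ref{lem-probe}, the probability that the samples are finished
and all their global targets avoid $A$ is at most $2e^{-ym}$.

The whole execution has at most $bH\le n^2$ probes. So there are at most
$n^2$ phases and at most $n^{2y}$ choices of the future rounds. There are
at most $n^{y\sqrt m}$ choices of $Y$. The claim fails with probability
at most
\[
n^2\sum_{y\ge1}2\,n^{2y+y\sqrt m}e^{-ym},
\]
which is negligible because $\sqrt m\ge\log^{10}n$.

Let $J=\lceil2\log b/\log m\rceil$. Applying the claim $J$ times shows
that the token of a full round of phase $J+1$ would contain the tokens of
more than $N/2$ rounds of phase $1$. It would thus contain at least
$(N/2)Q=W$ announcements. A process that knew this token would leave
instead of probing, so the round could have no informed probe. Hence
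phase $J+1$ has no full round, and there are at most $J+1$ phases.

The rounds that begin in a phase include at most $N$ full rounds and at
most one other round for each team. The lemma now follows from
(\ref{eq-teams}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-sparse}]
By Lemma~\ref{lem-round}, each round has conditional expected length
$O(G\log m)$ when it begins. The expected number of probes is therefore
$O(G\log m)$ times the expected number of rounds. By
Lemma~\ref{lem-phases}, and since there are never more than $n^2$ rounds,
this is $O((b+m^7\,\E[k])\log b)$. The additional $O(k\beta)$ steps are
within the same bound. For the second statement, apply
Lemma~\ref{lem-round} to every round with $t=\log^2n$.
\end{proof}

\section{Composition of mixers}
\label{sec-composition}

Fix one of the two mixers, with its ratio $\rho$ and cap $H$. We use it to
build a procedure $\Solve(B,S)$ for a block $B$ of size $b$. Processes
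enter missing at most $b$ jobs of $S$, and should return missing none.
Each process makes at most two recursive calls, in a block of size about
$\sqrt b$. Since the cost of a mixer per process is roughly proportional
to $\log b$, every depth of the recursion will cost about the same.

\subsection{Dividing the jobs}

Suppose that $b>H^5$. Divide $B$ into $K=b/b'$ blocks $B_1,\ldots,B_K$ of
size $b'=2^{\lceil(\log b)/2\rceil}$. We give each of them a fixed set of
jobs, so that few are overloaded and any moderate fraction of them covers
almost everything.

\begin{lemma}
\label{lem-sets}
There are sets of jobs $S_1,\ldots,S_K$ with the following properties.
\begin{enumerate}
\item[(a)] For every set $V$ of at most $b/H^3$ jobs, fewer than $K/(2H)$
indices $i$ have $|S_i\cap V|>b'$.
\item[(b)] Any $K/(2H)$ or more of the sets together contain all but
fewer than $b'$ of the $n$ jobs.
\end{enumerate}
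\end{lemma}

\begin{proof}
Put each job in each set independently with probability $H^2/K\le1$. For
fixed $V$, the mean of $|S_i\cap V|$ is at most $b'/H$, so it exceeds
$b'$ with probability at most $(e/H)^{b'}\le2^{-b'}$. Thus (a) fails with
probability at most
\[
2^K(n+1)^{b/H^3}\,2^{-b/(2H)} .
\]
A fixed collection of at least $K/(2H)$ sets avoids a fixed set of $b'$
jobs with probability at most $e^{-Hb'/2}$. Thus (b) fails with
probability at most $2^Kn^{b'}e^{-Hb'/2}$. Both bounds are less than
$1/2$, since $K\le\min(b',b/H^2)$ and $H\ge\log^4n$.
\end{proof}

A process executes $\Solve(B,S)$ as follows. Every mixer below is a
separate instance, run by $B$ on $S$.

\begin{enumerate}
\item Run $\lceil5\log H/\log\rho\rceil$ mixers in succession. If
$b\le H^5$, return.
\item Run a mixer.
\item Let $B_i$ be the block containing the process. If the process
misses at most $b'$ jobs of $S\cap S_i$, call $\Solve(B_i,S\cap S_i)$.
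\item Run a mixer.
\item Call $\Solve(B_i,S)$, as a new instance.
\end{enumerate}

Recursive calls have blocks of size at least $H^{5/2}$, which is large
enough for either mixer.

\subsection{The composition theorem}

\begin{theorem}
\label{thm-composition}
Suppose that the conclusion of Lemma~\ref{lem-progress} holds for the
mixers in Step~1 of every call, with $u=b,b/\rho,b/\rho^2,\ldots$ in
turn. If every process that enters $\Solve(B,S)$ misses at most $b$ jobs
of $S$, then every process that returns misses none.
\end{theorem}

\begin{proof}
Fix the execution and use induction on $b$. After Step~1 a process misses
fewer than $b/H^5$ jobs of $S$. This settles the case $b\le H^5$.

Otherwise, different processes may be missing different jobs. The purpose
of Step~2 is to confine all these jobs to one small set. By
(\ref{eq-heard}), each process that finishes Step~2 knows the entries of
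at least $b/H$ processes into that step. A random sample of $H^2$
processes avoids any one such set with probability at most $e^{-H}<1/b$.
So some set of at most $H^2$ entrants meets all of these sets. Let $V$ be
the union of their pools in Step~2. Then $|V|\le b/H^3$, and every job of
$S$ that any process misses after Step~2 lies in $V$.

Call $B_i$ \emph{light} if $|S_i\cap V|\le b'$. A member of a light block
passes the test in Step~3. The test also ensures the hypothesis of the
recursive call. By induction, a member of a light block that enters
Step~4 misses no job of $S\cap S_i$.

A process that finishes Step~4 knows the entries of at least $b/H$
processes into that step. They belong to at least $K/H$ of the blocks
$B_i$. By Lemma~\ref{lem-sets}(a), at least $K/(2H)$ of those blocks are
light. By Lemma~\ref{lem-sets}(b), the process now misses fewer than $b'$
jobs of $S$. So the induction hypothesis applies to Step~5.
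\end{proof}

\begin{lemma}
\label{lem-cost}
Suppose that $k$ processes enter $\Solve$ on the block of all $n$
processes.
\begin{enumerate}
\item[(a)] With the dense mixer and $\log H=\Theta(\lambda)$, the work is
$O(\lambda^3n\log n)$.
\item[(b)] With the sparse mixer and $m\le n^{1/9}$, the expected work is
\[
O\Bigl((n+m^7\,\E[k])\,\log n\cdot\log\frac{\log n}{\log m}\Bigr),
\]
and with probability $1-O(n^{-8})$ the work is $O((n+m^7k)\log^4n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Blocks at depth $i$ have size $b_i$ with
$\log b_i=\lceil2^{-i}\log n\rceil$, and each process belongs to at most
$2^i$ calls at that depth. The recursion stops once $\log b_i\le5\log H$.
So the number of depths is $\Delta=O(1+\log(\log n/\log H))$, and
\[
\sum_i2^i=O\Bigl(\frac{\log n}{\log H}\Bigr),\qquad
\sum_i2^i\log b_i\le2\Delta\log n .
\]
In case (a), each call runs $O(\lambda)$ mixers. By Lemma~\ref{lem-dense}
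the work is
\[
O\Bigl(n\lambda^2\sum_i2^i(\log b_i+\lambda^2)\Bigr)=O(\lambda^3n\log n).
\]
In case (b), each call runs $O(1)$ mixers. The block sizes of the calls
at depth $i$ sum to at most $2^in$, and their numbers of entrants sum to
at most $2^ik$. Now sum the bounds of Theorem~\ref{thm-sparse} over the
fewer than $n^2$ mixers.
\end{proof}

\section{Cooperative collects}
\label{sec-collects}

\subsection{The collect algorithm}

Let $m_1$ be the smallest power of two that is at least $\log^{20}n$. Let
$m_{j+1}$ be the largest power of two that is at most
$\min(m_j^{1.1},n^{1/9})$, and stop at the first $r$ with $m_r=n^{1/9}$.
Then $r=O(\lambda)$.

The algorithm has stages $0,\ldots,r+1$. Each is a separate instance of
$\Solve$ on all $n$ processes and all $n$ jobs.

\begin{itemize}
\item Stage $0$ uses the dense mixer with $H=m_1^8$.
\item Stage $j$, for $1\le j\le r$, uses the sparse mixer with $m=m_j$.
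\item Stage $r+1$ runs the same code as stage $r$, but the cap is not
enforced.
\end{itemize}

In every stage but the last, a process that has taken $H$ steps in the
stage without returning abandons it and enters the next one. A process
that returns from any stage executes whatever jobs it still misses, and
outputs the $n$ values.

\begin{theorem}
\label{thm-collect}
This algorithm is a wait-free one-shot collect whose output is always
correct. Against any strong adversary, its expected work is
\[
O\bigl(n\log n\,(\log\log n)^3\bigr).
\]
For each fixed $\epsilon>0$, if the adversary runs at most
$n^{1-\epsilon}$ processes, the expected work is $O(n\log n)$.
\end{theorem}

\begin{proof}
The final executions of missing jobs ensure correctness. In the last
stage $n\le H^5$, so $\Solve$ consists of $O(1)$ mixers. A process makes
at most $W=O(n\log n)$ probes in each, because it knows its own credit.
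So every process finishes within $O(n\log n)$ of its own steps. In
particular, Lemma~\ref{lem-progress} applies to the last stage as well,
and events of probability $O(n^{-7})$ contribute $o(1)$ to the expected
work.

There are fewer than $n^2$ mixers in all. By Lemma~\ref{lem-progress} and
Theorem~\ref{thm-composition}, with probability $1-O(n^{-8})$ no process
that returns from a stage has any jobs left to execute. It remains to
bound the work inside the stages.

Let $k_j$ be the number of processes that enter stage $j$. We claim that,
with probability $1-O(n^{-7})$,
\begin{equation}
\label{eq-survivors}
k_j\le n/m_j^7\quad(1\le j\le r),\qquad k_{r+1}\le m_r^3 .
\end{equation}
Each process entering stage $1$ has taken $m_1^8$ steps in stage $0$. So
Lemma~\ref{lem-cost}(a) gives $k_1\le n/m_1^7$. If $k_j\le n/m_j^7$, then
by Lemma~\ref{lem-cost}(b) the work in stage $j$ is $O(n\log^4n)$, except
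with probability $O(n^{-8})$. Since $m_j^{0.3}\ge\log^6n$,
\[
k_{j+1}=O(n\log^4n)/m_j^8\le n/m_j^{7.7}.
\]
This is at most $n/m_{j+1}^7$ when $j<r$, and equals $m_r^{1.3}$ when
$j=r$. This proves (\ref{eq-survivors}).

By Lemma~\ref{lem-cost}, stage $0$ costs $O(\lambda^3n\log n)$. By
(\ref{eq-survivors}), $m_j^7\,\E[k_j]=O(n)$, so each of stages
$1,\ldots,r$ has expected cost $O(\lambda n\log n)$. Together they cost
$O(\lambda^2n\log n)$.

In a mixer of the last stage, $b=G=n$. As long as at most $\mu=m_r^3$
processes have entered, there is a single team. The token of its first
round contains $Q=W$ announcements, so this round is never completed, and
it contains all the probes. By Lemma~\ref{lem-round} and
(\ref{eq-survivors}), the last stage has expected cost $O(n\log n)$. This
proves the first bound.

Finally, suppose that at most $n^{1-\epsilon}$ processes run. A stage with
an enforced cap $H\le n^\epsilon$ costs at most $n$, so all such stages
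together cost $O(\lambda n)$. For large $n$ they include stage $0$. The
number of other stages is bounded in terms of $\epsilon$, and so is the
ratio $\log n/\log m$ in each. Each therefore has expected cost
$O(n\log n)$.
\end{proof}

\subsection{Lower bound}

The $\Omega(n\log n)$ lower bound is not new. We include a proof of the
form that we need, which covers randomized algorithms and any number of
participants.

\begin{theorem}
\label{thm-lower}
For every always-correct one-shot collect algorithm and every
$2\le k\le n$, there is an adversary that runs $k$ processes and forces
$\Omega(n\log k)$ expected work.
\end{theorem}

\begin{proof}
Choose a random sequence $p_1,\ldots,p_k$ of distinct processes, and run
each to completion in turn. Fix the inputs and all the coins. A process
running alone must read all $n-1$ other registers, and $p_i$ behaves as
if it were alone until it reads the register of a predecessor. Given
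$p_i$, its predecessors are a uniform $(i-1)$-subset of the other
processes. For $i\ge2$, the first of them has expected position $n/i$ in
the order in which $p_i$ first reads the other registers. The expected
work is at least $\sum_{i=2}^kn/i$.
\end{proof}

For fixed $0<\epsilon<1$, taking $k=\lfloor n^{1-\epsilon}\rfloor$ shows
that the second bound of Theorem~\ref{thm-collect} is tight.

\section{Applications}
\label{sec-applications}

\subsection{Competitive latency}
\label{sec-latency}

Now let processes perform collects repeatedly, each possibly beginning
with a change to the process's own input. Every value returned must be
\emph{fresh}: it must have been in its register at some time during the
operation.

In the latency model~\cite{AADW}, a schedule $\sigma$ specifies both the
requests and the slots in which processes may take steps. An operation
starts at its process's first slot after the request, and a process with
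no operation in progress is idle. The number of slots in which an
algorithm $A$ is not idle is $\work(A,\sigma)$. A candidate $A$ is
compared with a \emph{champion} $A^*$, which must be correct on all
schedules but may be chosen with knowledge of $\sigma$. We consider
finite schedules that let both algorithms finish each operation before
the next request to the same process. The strong adversary may construct
$\sigma$ while watching the candidate. The competitive latency is the
worst ratio of $\E[\work(A,\sigma)]$ to $\E[\work(A^*,\sigma)]$.

Our candidate runs a sequence of one-shot collects, numbered
$1,2,\ldots$, with separate histories. An operation begins by writing a
new timestamp, together with any new value, to the input field. The
process then runs the instances that it has not yet run, in order. In
instance $e$, a process that executes a job tags the result with the
timestamps that it obtained from instance $e-1$. The operation returns as
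soon as it completes an instance in which all $n$ results are tagged with
its own timestamp. Each of these values was read by a process that had
already seen that timestamp, so the values are fresh.

\begin{theorem}
\label{thm-latency}
This algorithm has competitive latency $O(\log n\,(\log\log n)^3)$
against a strong adversary. Every always-correct algorithm has
competitive latency $\Omega(\log n)$.
\end{theorem}

\begin{proof}
Let $t_e$ be the time at which some process first enters instance $e$,
and let $I$ be the number of instances entered. If an operation starts
before $t_e$, then, while it is in progress, everyone who completes
instance $e$ obtains its timestamp. So the operation goes no further than
instance $e+1$.

Let $3\le e<I$. Some process completes instance $e$ by time $t_{e+1}$, so
the candidate takes at least $n$ steps of that instance between $t_e$ and
$t_{e+1}$. All of them belong to operations that started after $t_{e-2}$.
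If the champion is idle in none of these slots, it does $n$ work.
Otherwise, one of its collects starts and finishes between $t_{e-2}$ and
$t_{e+1}$. Every register other than the collector's must be read during
that collect. If one were not, its owner could have changed it just
beforehand without affecting the result, as observed in~\cite{AW}. In
either case the champion does at least $n-1$ work between $t_{e-2}$ and
$t_{e+1}$.

These intervals are disjoint for $e=3,6,9,\ldots$, and the champion's
first collect also requires $n-1$ work. Hence
$I=O(\work(A^*,\sigma)/n)$ in every execution. Conditioned on the past
when an instance is first entered, its expected work is bounded by
Theorem~\ref{thm-collect}. The initial writes cost one step per
operation, which the champion also pays. Summing gives the upper bound.

For the lower bound, request a collect from every process and give each
one step. Then run them to completion in a random order
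$p_1,\ldots,p_n$. After the initial steps, no register holds information
about another process's input. So a process running alone must still read
at least $n-2$ other registers. As in Theorem~\ref{thm-lower}, $p_i$ takes
at least $n/i-1$ expected steps for $i\ge2$, for a total of
$\Omega(n\log n)$.

The champion uses the initial steps to write timestamps. Its process
$p_1$ reads all the timestamps, then reads all the inputs, and writes
both. Every other process reads the register of $p_1$ and finds its own
timestamp there; on a schedule where it does not, it reads all the
registers itself. The champion's work is $O(n)$.
\end{proof}

\subsection{Task allocation}

The proof of Theorem~\ref{thm-collect} uses nothing about a job except
that any process can execute it in $O(1)$ steps and that it may be
repeated. So $n$ processes can perform any $n$ such tasks, and each learn
all the results, in expected work $O(n\log n\,(\log\log n)^3)$. This
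includes the Write-All problem of Kanellakis and Shvartsman~\cite{KS}. For
comparison, the randomized algorithm of Alistarh, Bender, Gilbert, and
Guerraoui~\cite{ABGG} does $O(n\log^3n)$ work for these parameters against
an adaptive adversary. The models differ: their registers are small and
multi-writer, while ours are large and single-writer.

\section{Conclusions}
\label{sec-conclusions}

Against a strong adversary, the randomized work complexity of cooperative
collect is $n\log^{1+o(1)}n$, and its optimal competitive latency is
$\log^{1+o(1)}n$. Adversarial timing therefore adds very little to the
synchronous cost of sharing information.

\subsection{Related work}

Several ingredients of our algorithm have precedents. Spreading values by
random reads, and certifying freshness by timestamps, appear in Aspnes and
Hurwood~\cite{AH}. Announcing an operation so that others can finish it
is the helping technique of Herlihy~\cite{Herlihy}. Alistarh,
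Gelashvili, and Vladu~\cite{AGV} limit a strong adversary in leader
election by making a process publish a commitment before it flips a coin.
Our lists follow the same principle. Here the commitment is itself random,
and is long enough that the adversary cannot suppress all the promising
ones.

Fixed random permutations were used for asynchronous cooperation by
Anderson and Woll~\cite{AWoll} and by Ajtai et al.~\cite{AADW}, and
expansion is central to~\cite{CKS}. The cost of one level of the dense
mixer is bounded by the same kind of packing argument as the cost of the
greedy on-line Steiner tree~\cite{IW}. Lemma~\ref{lem-sets} is a standard
random construction of the kind used for samplers and dispersers.

\subsection{Open problems}

We have not removed the factor $(\log\log n)^3$, and we do not know
whether $O(n\log n)$ work is possible when all $n$ processes may run. The
orderings and sets in Lemmas~\ref{lem-dense} and~\ref{lem-sets} are
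obtained by counting, and it would be useful to have explicit ones. The
sparse mixer depends on coins that the adversary cannot predict, so the
deterministic complexity of collect remains open.

Finally, Theorem~\ref{thm-latency} amortizes work over the whole
execution. It does not bound the work needed to finish the collects in
progress at an arbitrary moment, which is the quantity that Aspnes and
Waarts~\cite{AW} use to bound competitive throughput. We do not know
whether that quantity can also be made $n\log^{1+o(1)}n$.

\end{document}
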